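# Resolution of singularities and weak factorization for superschemes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Hironaka's theorem for superschemes. In characteristic zero, every generically nonsingular superscheme has a resolution of singularities that commutes with smooth morphisms, and every ideal on a smooth superscheme has a functorial principalization. Supergroup actions and odd vector fields therefore lift to the resolution. We also construct smooth compactifications and prove the weak factorization theorem for smooth proper superschemes. In positive characteristic, existence of resolutions reduces to the classical problem, but functorial resolution fails already in dimension $1|1$.

## 1. Introduction

All superschemes are separated and of finite type over a perfect field $k$, and odd elements square to zero. Nonsingular then means smooth, that is, locally étale over some $\mathbb A^{m|n}$.

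Masuoka and Zubkov [MZ] developed the dimension theory of superschemes and characterized the nonsingular ones. They observed that an integral superscheme can be singular everywhere. Following them, we call $X$ *generically nonsingular* if its smooth locus $X_{\rm sm}$ is dense. This condition is necessary for $X$ to be birational to a smooth superscheme. We show that in characteristic zero it suffices for a canonical resolution.

An *snc divisor* is an effective Cartier divisor given Zariski locally by a product of distinct even coordinates. A *resolution* of $X$ is a proper morphism $\pi:X'\to X$ with $X'$ smooth, which is an isomorphism over $X_{\rm sm}$, together with an snc divisor $D$ whose support is $X'\setminus\pi^{-1}(X_{\rm sm})$.

**Theorem A (functorial resolution).** *Let $\operatorname{char}k=0$. Every generically nonsingular superscheme has a resolution. The resolutions can be chosen so that, for every smooth morphism $X_1\to X$, the resolution of $X_1$ is the pull-back of that of $X$.*

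**Theorem B (principalization and embedded resolution).** *Let $\operatorname{char}k=0$, and let $I$ be any coherent ideal on a smooth superscheme $Y$.*

1. *There is a sequence of blow-ups $Y_s\to\dots\to Y_0=Y$ such that $I\mathcal O_{Y_s}$ is locally generated by a monomial in the equations of the exceptional divisors. The centres are smooth, lie over $V(I)$, and have normal crossings with the exceptional divisors. The sequence commutes with smooth morphisms, after omitting blow-ups with empty centre.*
2. *Suppose $X=V(I)$ is irreducible and generically nonsingular. Then for some $i$, the map $Y_i\to Y$ is an isomorphism away from $X\setminus X_{\rm sm}$, and the closure of $X_{\rm sm}$ in $Y_i$ is smooth and transverse to the exceptional divisors. This closure is the resolution of Theorem A.*

**Corollary C (symmetries).** *Let $\operatorname{char}k=0$, and let $(X',D)$ be the resolution of Theorem A.*

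1. *Every even or odd vector field on $X$ lifts to $X'$ and is tangent to $D$.*
2. *Every action of a smooth algebraic supergroup on $X$ lifts to $(X',D)$.*
3. *If $k$ is algebraically closed, every homogeneous space $G/K$ of an affine algebraic supergroup has a smooth equivariant compactification with invariant snc boundary.*

For the next theorem, let $(\mathrm R_m)$ be the following classical statement. For every integral $m$-dimensional variety $W$ and every nonempty smooth open $W^\circ\subset W$, there is a proper morphism from a smooth variety to $W$ which is an isomorphism over $W^\circ$, such that the complement of $W^\circ$ upstairs is an snc divisor. This holds in characteristic zero [H1], and in every characteristic for $m\le3$, by [CP, Theorem 1.1] and [CJS, Corollary 0.4].

**Theorem D (any characteristic).** *Assume $(\mathrm R_m)$, and let $X$ be an irreducible superscheme with $\dim X_{\rm red}=m$.*

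1. *If $X$ is generically nonsingular, it has a resolution.*
2. *If $X$ is smooth, it is the complement of an snc divisor in a smooth proper superscheme.*

*In particular, both statements hold in characteristic zero, and in every characteristic when $m\le 3$, for any odd dimension.*

Functoriality cannot be added here: Theorem A is false in every positive characteristic (Example 5.2).

**Theorem E (weak factorization).** *Let $\operatorname{char}k=0$, and let $X_1,X_2$ be smooth proper irreducible superschemes with a common nonempty open part $U$. Then $X_1$ and $X_2$ are joined by a chain of blow-ups and blow-downs of smooth proper superschemes, with smooth centres disjoint from $U$.*

### Previous work

For ordinary schemes, resolution is due to Hironaka [H1]. Its functorial form is due to Villamayor [V] and Bierstone–Milman [BM1, BM2], with later proofs by Włodarczyk [W1] and Kollár [K]. Weak factorization is due to Abramovich–Karu–Matsuki–Włodarczyk and to Włodarczyk; see [AKMW, W2].

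For superschemes, regularity and dimension are treated in [Sc, MZ, ZK], and general foundations in [BHP]. Singular supervarieties with supergroup actions are studied by Sherman [Sh] and by Jankowski [J], who gives a smoothness criterion in the toric case. I know of no earlier general theorem on resolution, principalization, smooth compactification or factorization for superschemes.

### Method

Theorem A is the main result. Resolving $X_{\rm red}$ does not give it, because odd vector fields need not preserve $X_{\rm red}$. The classical algorithms also meet two obstacles.

* **Order is not additive.** The algorithms replace a marked ideal $(I,d)$ by $(I^a,ad)$ when forming sums, coefficient ideals and companion ideals. But $(\theta_1\theta_2)$ has order two and square zero. We never take powers. We use families of weighted functions instead, and allow rational exponents on exceptional divisors.
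* **Maximal contact has two parities.** For $x\theta$, both $x=0$ and $\theta=0$ are hypersurfaces of maximal contact. No automorphism relates them, so the uniqueness statement used in [W1, K] fails. We glue by test sequences, as in [H2, BM2], and induct on even plus odd dimension.

Maximal contact goes back to Giraud [G]. The residual order, the monomial step and the passage from principalization to resolution follow [V, EV]. The two-stage induction and the comparison of embeddings follow [W1, K]. Sections 2–5 give full proofs and use no classical resolution theorem. Section 6 independently deduces Theorems D and E from their classical counterparts, by rescaling the odd coordinates along the boundary.

## 2. Blow-ups and orders

Until Example 5.2, $\operatorname{char}k=0$. "Subscheme" means sub-superscheme, and "point" means closed point. Functions and vector fields are homogeneous. Dimension and codimension are *total*, so $\mathbb A^{m|n}$ has dimension $m+n$.

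We use the following standard facts; see [MZ, BHP] for background.

* Coordinates at a point $p$ of a smooth superscheme are homogeneous lifts of a basis of $\mathfrak m_p/\mathfrak m_p^2$. The completed local ring is the power series ring in them.
* A smooth closed subscheme $Z$ of a smooth superscheme is locally cut out by coordinates, and each $I_Z^n/I_Z^{n+1}$ is locally free on $Z$.
* A section of a locally free sheaf on a connected smooth superscheme is determined by any one germ.
* Smooth morphisms satisfy the Jacobian criterion and infinitesimal lifting.
* Affineness and properness can be tested on the underlying reduced schemes.

### Pairs and centres

A *pair* $(Y,E)$ consists of a smooth superscheme $Y$ and a finite ordered list $E$ of smooth divisors, possibly empty or disconnected. We require that the members $H$ through any point are cut out by distinct even members $x_H$ of one coordinate system.

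A *centre* is a smooth closed subscheme $Z$ such that, at each point of $Z$, this system can be chosen with $Z$ cut out by some of the coordinates. Equivalently, at each point $p\in Z$, the equations of the members through $p$ that do not contain $Z$ near $p$ restrict to part of a coordinate system on $Z$.

A centre $N$ is *transverse* to $E$ if no member contains a component of $N$. Then $(N,E|_N)$ is a pair. By the criterion just given, a subscheme $Z\subset N$ is a centre for $(N,E|_N)$ exactly when it is a centre for $(Y,E)$. Coordinates can then be adapted to $N$, $Z$ and $E$ simultaneously.

The blow-up of a centre is $\sigma:Y'=\operatorname{Proj}\bigoplus I_Z^n\to Y$. Suppose that locally $Z=V(u_1,\dots,u_s)$. Odd elements lie in every prime, so $Y'$ is covered by the charts
$$\operatorname{Spec}\mathcal O_Y[u_1/e,\dots,u_s/e],$$
where $e$ runs over the even $u_i$. On such a chart, $e$, the other ratios $u_i/e$ and the remaining coordinates are étale coordinates. The exceptional divisor is $F=V(e)$.

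Thus $\sigma$ is proper and commutes with smooth base change. We get a pair $(Y',E')$, where $E'$ lists the strict transforms of the members of $E$, followed by $F$. If $N\supset Z$ is transverse to $E$, its strict transform is the blow-up of $N$ in $Z$. It is transverse to $E'$ and has the same codimension as $N$.

If all the $u_i$ are odd, there are no charts, and the blow-up deletes the component of $Y$ in question. We allow this.

### Orders

For a connected centre $Z$ and a function $g$, put
$$\operatorname{ord}_Zg=\sup\{n: g_p\in I_{Z,p}^n\}.$$
This is independent of $p\in Z$, because the sheaves $I_Z^n/I_Z^{n+1}$ are locally free. It is the least degree, in the coordinates defining $Z$, of a monomial in the Taylor series of $g$. Hence orders are preserved by smooth pull-back. Since $x_H$ is even, we also have
$$\operatorname{ord}_Z(x_Hg)=\operatorname{ord}_Zx_H+\operatorname{ord}_Zg.$$
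A point $p$ is a centre, and $\operatorname{ord}_pg\ge n$ exactly when all derivatives of $g$ of order less than $n$ vanish at $p$.

A *fractional function* is a formal product $f=g\,x^A$, where $g$ is a function and $A$ is a rational combination of components of members of $E$. Locally we ignore unit factors and identify $(gx_H)x^A$ with $g\,x^{A+H}$. Put
$$\operatorname{ord}_Zf=\operatorname{ord}_Zg+\operatorname{mult}_ZA,$$
where $\operatorname{mult}_ZA$ is the sum of the coefficients of the components containing $Z$.

Call $f$ *effective* if it can be written locally with $A\ge0$. In that case $0\le\operatorname{ord}_Zf\le\operatorname{ord}_pf$ for $p\in Z$, and $\operatorname{ord}_pf$ is upper semicontinuous in $p$.

The *transform* of $f$ with weight $d$ under the blow-up of $Z$ is $f'=\sigma^*f\cdot x^{-dF}$. If $m=\operatorname{ord}_Zg<\infty$, then
$$f'=g'\,x^{A'+(\operatorname{ord}_Zf-d)F},\qquad g'=\sigma^*g/e^m, \tag{2.1}$$
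where $A'$ is the strict transform of $A$. So $f'$ is effective if $f$ is effective and $\operatorname{ord}_Zf\ge d$.

**Lemma 2.1.** *If $p\in Z$ and $\operatorname{ord}_pg=\operatorname{ord}_Zg=m<\infty$, then $\operatorname{ord}_{p'}g'\le m$ at every point $p'$ over $p$.*

*Proof.* The initial form of $g$ at $p$ is a nonzero form of degree $m$ in the $u_i$. The restriction of $g'$ to the fibre over $p$ is obtained from it by setting $e=1$. This is a nonzero polynomial of degree at most $m$, so some derivative of it of order at most $m$ is a nonzero constant. Restriction can only increase the order. ∎

## 3. Presentations and test sequences

A *presentation of codimension $r$* on $(Y,E)$ consists of:

* a centre $N$ of pure codimension $r$, transverse to $E$ and possibly empty;
* a finite family $S$ of pairs $(f,d)$, where $f$ is an effective fractional function on $(N,E|_N)$ and $d\in\mathbb Q_{>0}$.

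For a connected centre $Z\subset N$, put
$$\mu_Z=\min_{(f,d)\in S}\frac{\operatorname{ord}_Zf}{d}\in\mathbb Q\cup\{\infty\}.$$
A centre is *admissible* if it is a subscheme of $N$ and each of its components has $\mu\ge1$. The *support* is the closed set of admissible points. It contains every admissible centre.

Under the blow-up of an admissible centre, we replace $N$ by its strict transform and each $(f,d)$ by $(f',d)$. Under a smooth morphism we pull back. In both cases the new support maps into the old one.

A *test sequence* is a finite sequence of smooth morphisms and blow-ups of centres, starting from $(Y,E)$. A presentation *permits* it if each centre is admissible for the current transform. This condition is local on $Y$. Two presentations are *equivalent* if they permit the same test sequences.

A *datum of codimension $r$* is a finite open cover of $Y$ with presentations of codimension $r$ that are equivalent on overlaps. Supports, transforms, permitted sequences and equivalence make sense for data. Equivalent data may have different codimensions. They have the same support, and their transforms are equivalent.

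Along a test sequence, define a divisor $B$ by starting with $0$, pulling back at each step, and adding $F$ at each blow-up. If $\pi$ is the composite morphism, the transform of $(f,d)$ is $\pi^*f\cdot x^{-dB}$. So the condition imposed by $(f,d)$ on a further connected centre $Z$ is
$$\operatorname{ord}_Z\pi^*f\ge d\,b_Z,\qquad b_Z=1+\operatorname{mult}_ZB. \tag{3.1}$$
This description also shows that the finite values of $\mu$, for all transforms of a fixed datum, have a common denominator.

The next lemma adapts a device of Hironaka [H2].

**Lemma 3.1.** *Equivalent presentations of the same codimension $r$ have the same $\mu_Z$ for every connected admissible centre $Z$.*

*Proof.* We may shrink $Y$ around a point of $Z$. Pull back to $Y\times\mathbb A^{1|0}$, with new coordinate $t$, and put $L=Z\times\mathbb A^{1|0}$. Blow up $L\cap V(t)$, restrict to the chart of $t$, and replace $L$ by its strict transform. Do this $n\ge1$ times. This test sequence does not depend on the presentation.

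Each step divides the coordinates defining $Z$ by $t$. The transform of $f$ keeps order $\operatorname{ord}_Zf$ along $L$, so every centre is admissible.

Let $N_n$ be the final transform of $N$, and put $C=N_n\cap V(t)$. Then $C$ is the normal bundle of $Z$ in $N$, so it is connected, of codimension $r+1$. A function $g$ of order $m$ along $Z$ pulls back to $t^{nm}$ times a function whose restriction to $C$ is the nonzero initial form of $g$. Hence the transform of $(f,d)$ has order $n(\operatorname{ord}_Zf-d)$ along $C$, and
$$\mu_C=n(\mu_Z-1).$$

Now continue by blowing up nonempty centres of pure codimension $r+1$, each contained in the latest exceptional divisor. The first such centre, if admissible, lies in $C$ and therefore equals $C$. Blowing up $C$ leaves $N_n$ unchanged. The new exceptional divisor cuts out $C$ again, and $\mu_C$ drops by one.

So the largest permitted number of these further blow-ups is $\lfloor n(\mu_Z-1)\rfloor$, and there is no bound if $\mu_Z=\infty$. These numbers depend only on $r$ and the equivalence class. As $n$ varies, they determine $\mu_Z$. ∎

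The proof uses only total codimension. This is what lets us compare hypersurfaces of opposite parities.

**Lemma 3.2 (maximal contact).** *Suppose $(g,m)\in S$, where $g$ is an ordinary function and $m$ is an integer. Let $z$ be obtained from $g$ by applying $m-1$ vector fields on $N$. Then every sequence permitted by $(N,S)$ is permitted by $(N,\{(z,1)\})$.*

*Proof.* For an ideal $I$, let $\Delta(I)$ be generated by $I$ and the first derivatives of its sections. We show that the relation $z\in\Delta^{m-1}(g)$ persists for the transforms. This suffices, because $g\in I_Z^m$ implies $\Delta^{m-1}(g)\subset I_Z$.

Under a smooth morphism, vector fields lift locally, so the relation persists.

Under a blow-up, $e\xi$ is regular on the chart of $e$ for every vector field $\xi$, as one sees by applying it to $u_i/e$. If $\sigma^*h=e^lh'$, then
$$\sigma^*(\xi h)=e^{l-1}\bigl(l\,\xi(e)\,h'+(e\xi)(h')\bigr).$$
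Hence $e^{1-l}\sigma^*\Delta(I)\subset\Delta(e^{-l}\sigma^*I)$ whenever $I\subset I_Z^l$. Apply this $m-1$ times. ∎

**Lemma 3.3 (coefficients).** *Let $(N,S)$ be a presentation of codimension $r$.*

*(a) Let $P\subset N$ be a centre of codimension one in $N$, even or odd, transverse to $E$. Locally on $Y$ there is a presentation $(P,S_P)$ that permits exactly those sequences which are permitted by $(N,S)$ and have all centres in the strict transforms of $P$.*

*(b) The same holds for $P=N\cap H$, where $H$ is a member of $E$. In this case $(P,S_P)$ is a presentation on $(Y,E\setminus H)$.*

*Proof.* (a) Away from $P$, take the empty presentation. Otherwise we may assume that $N$ is affine, that $P=V(z)$, and that each $f$ is written as $g\,x^A$ with $A\ge0$.

By infinitesimal lifting, the completion of $N$ along $P$ retracts onto $P$. This identifies its functions with $\mathcal O_P[[z]]$. Expand $g=\sum z^lg_l$, where $l\le1$ if $z$ is odd. Put $f_l=g_l\,x^{A|_P}$ and
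$$S_P=\{(f_l,\,d-l):(f,d)\in S,\ l<d\}.$$

Consider a test sequence with centres in the strict transforms $P_i\subset N_i$ of $P$. We claim that the completion of $N_i$ along $P_i$ is locally $\mathcal O_{P_i}[[z_i]]$, in such a way that
$$\pi^*g=\sum_l(\beta z_i)^l\,\pi^*g_l, \tag{3.2}$$
where $\beta$ is an equation of $B|_{P_i}$.

At a smooth step, the retraction onto $P_i$ lifts locally to a retraction onto $P_{i+1}$, because $P_{i+1}\to P_i$ is smooth. We then pull back $z_i$.

At a blow-up, the ideal of the centre is generated by $z_i$ and the ideal $\mathfrak a$ of the centre in $P_i$. On the chart of an even coordinate $e\in\mathfrak a$, the retraction extends to $\mathcal O_{P_i}[\mathfrak a/e]$. We put $z_{i+1}=z_i/e$, and $\beta$ is multiplied by $e$. This proves the claim.

For a connected centre $Z\subset P_i$, the order of $\sum z_i^lh_l$ along $Z$ is $\min_l(l+\operatorname{ord}_Zh_l)$. Also $\beta$ is a monomial in even coordinates. By transversality, $\operatorname{mult}_Z\pi^*A$ is the same on $N_i$ and on $P_i$. So (3.2) gives
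$$\operatorname{ord}_Z\pi^*f=\min_l\bigl(l\,b_Z+\operatorname{ord}_Z\pi^*f_l\bigr).$$
Thus (3.1) holds for $(f,d)$ exactly when $\operatorname{ord}_Z\pi^*f_l\ge(d-l)b_Z$ for all $l$. The conditions with $l\ge d$ are automatic. The others are the conditions imposed by $S_P$.

(b) A subscheme of $H$ is a centre for $E$ exactly when it is a centre for $E\setminus H$. So the test sequences in question are the same for both lists.

Write locally $f=x_H^a\tilde f$, where $a\ge0$ and $\tilde f$ is effective for $E\setminus H$. When all centres lie in the strict transforms $H_i$ of $H$, we have $\pi^*H=H_i+B$. Hence, for $Z\subset P_i$,
$$\operatorname{ord}_Z\pi^*f=a\,b_Z+\operatorname{ord}_Z\pi^*\tilde f.$$
We may therefore replace $(f,d)$ by $(\tilde f,d-a)$, and discard it if $a\ge d$. Now apply (a) on $(Y,E\setminus H)$. ∎

For a datum $\mathfrak D$ of codimension $r$, the presentations in (b) are equivalent on overlaps, since their permitted sequences are described in terms of $\mathfrak D$ and $H$. They form a datum $\mathfrak D_H$ of codimension $r+1$ on $(Y,E\setminus H)$. Its equivalence class depends only on that of $\mathfrak D$.

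Finally, suppose $Y$ is a transverse centre of pure codimension $c$ in a pair $(Y^+,E^+)$, with $E=E^+|_Y$. The presentations of $\mathfrak D$, together with the empty presentation off $Y$, form a datum $\mathfrak D^+$ of codimension $r+c$ on $Y^+$. It permits exactly the sequences whose centres lie in the strict transforms of $Y$ and whose restrictions to $Y$ are permitted by $\mathfrak D$.

## 4. The algorithm

**Theorem 4.1.** *To every datum $\mathfrak D$ of codimension $r$ one can assign a finite permitted sequence $R_r(\mathfrak D)$ of blow-ups with nonempty centres, with the following properties.*

*(a) The final transform has empty support.*

*(b) Equivalent data of codimension $r$ receive the same sequence. Empty members of $E$ have no influence on it.*

*(c) For smooth $\varphi$, the sequence $R_r(\varphi^*\mathfrak D)$ is the pull-back of $R_r(\mathfrak D)$, with empty centres omitted.*

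*(d) The sequences $R_{r+c}(\mathfrak D^+)$ and $R_r(\mathfrak D)$ have the same centres.*

We induct on $\dim Y-r$. In (c) and (d) we induct on the larger of the two values involved. If $\dim Y<r$, all presentations are empty and we take the empty sequence. So we may assume that $R_{r+1}$ is available on $Y$ and its blow-ups.

### Tight data

Call a datum $\mathfrak C$ of codimension $r$ *tight* if $\mu_p=1$ at every point of its support. We first construct a permitted sequence $T_r(\mathfrak C)$ that empties the support of a tight datum.

Call the present members of $E$ *old*. For each old member in order, apply $R_{r+1}(\mathfrak C_H)$, where $H$ and $\mathfrak C$ denote the current transforms. Afterwards the support misses the strict transform of $H$, and this remains true under later blow-ups. Let $\mathfrak C'$ be the transform after all old members have been treated.

**Claim.** *$\mathfrak C'$ is equivalent to a datum of codimension $r+1$.*

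*Proof.* Off the support, use the empty presentation. Let $q$ be in the support of $\mathfrak C'$, and let $p=p_0,p_1,\dots,q$ be its images at the successive stages. All of them lie in the supports.

By tightness, a presentation of $\mathfrak C$ at $p$ contains a pair $(f,d)$ with $\operatorname{ord}_pf=d$. Write $f=g\,x^A$ with $A\ge0$, and put $m=\operatorname{ord}_pg$. We show inductively that the transform of $f$ near $p_i$ is $g_i\,x^{A_i}$, where $A_i$ is the strict transform of $A$, and
$$\operatorname{ord}_{p_i}g_i=m,\qquad \operatorname{mult}_{p_i}A_i=d-m.$$

Nothing changes if the centre misses $p_i$. Otherwise let $Z$ be its component through $p_i$. Admissibility forces $\operatorname{ord}_Zg_i=m$ and $\operatorname{mult}_ZA_i=d-m$. By (2.1), the next transform has the stated form. Neither of the two numbers increases at $p_{i+1}$; for the first, this is Lemma 2.1. Their sum is at least $d$, since $p_{i+1}$ lies in the support. So both are unchanged.

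No old member passes through $q$. Hence $d=m$, and $A=0$ near $p$. Choose a derivative $z$ of $g$ of order $m-1$ with $\operatorname{ord}_pz=1$. Near $p$, the subscheme $P=V(z)\subset N$ is a smooth hypersurface, even or odd.

By Lemma 3.2, over this neighbourhood all centres used so far lie in the strict transforms of $P$. So do all centres of every permitted continuation. The current strict transform of $P$ is transverse to the new exceptional divisors, by §2 applied with an empty initial list. Near $q$ these are the only members of the list. Lemma 3.3(a) now gives a presentation of codimension $r+1$ equivalent to $\mathfrak C'$ near $q$. ∎

Complete $T_r(\mathfrak C)$ by applying $R_{r+1}$ to the datum in the Claim. By (b) for $R_{r+1}$, the whole sequence depends only on the equivalence class of $\mathfrak C$.

### General data

We construct $R_r(\mathfrak D)$ in three steps, stopping whenever the support is empty. We keep the notation $\mathfrak D$ for the transforms.

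**Step 1: infinite order.** In a presentation, the points with $\mu_p=\infty$ form a union of components of $N$. This union is admissible. So on an overlap it is contained in the subscheme $N$ of any other presentation, and by codimension it is a union of components of that subscheme. By Lemma 3.1, these unions glue to a centre.

Blow up this centre. This removes the components in question from $N$, so $\mu_p$ is now finite everywhere. By upper semicontinuity it is bounded.

**Step 2: lowering the residual order.** We carry along a rational combination $M$ of exceptional divisors, initially $0$, such that
$$f\,x^{-dM}\text{ is effective for every }(f,d)\text{ in every presentation}. \tag{4.1}$$
Let $\nu\ge0$ be the maximum of $\mu_p-\operatorname{mult}_pM$ on the support. It is well defined by Lemma 3.1.

If $\nu>0$, enlarge each family $S$ to
$$S\cup\{(f\,x^{-dM},\ \nu d):(f,d)\in S\}. \tag{4.2}$$
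Let $M$ transform by pull-back under smooth morphisms, and under blow-ups by
$$M'=\sigma^*M+(\nu-1)F. \tag{4.3}$$
We have
$$\sigma^*(f\,x^{-dM})\,x^{-\nu dF}=f'\,x^{-dM'}.$$
So the transform of (4.2) is the family (4.2) formed from the transforms of $S$ and $M$. In particular, (4.1) persists along sequences permitted by (4.2).

It follows that (4.2) permits exactly those sequences permitted by $\mathfrak D$ in which every component $Z$ of every centre satisfies
$$\mu_Z-\operatorname{mult}_ZM\ge\nu.$$
By Lemma 3.1, this description is independent of the presentation. Thus the families (4.2) form a datum $\mathfrak C$, the *companion*. Its class depends only on $M$ and the class of $\mathfrak D$.

The support of $\mathfrak C$ is the part of the support of $\mathfrak D$ where the maximum $\nu$ is attained, and $\mathfrak C$ is tight. Apply $T_r(\mathfrak C)$. Afterwards $\mu_p-\operatorname{mult}_pM<\nu$ everywhere on the support of $\mathfrak D$.

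Repeat with the new maximum. The values of $\mu$ lie in a fixed group $\frac1a\mathbb Z$. By (4.3), so do all coefficients of $M$ and all values of $\nu$. After finitely many rounds, the support is empty or $\nu=0$.

**Step 3: the monomial case.** Now, at each point of the support, some $f\,x^{-dM}$ is a unit. Transform $M$ by (4.3) with $\nu=0$. The functions $f\,x^{-dM}$ then simply pull back, so this property and (4.1) persist under admissible blow-ups. Hence $\mu_p=\operatorname{mult}_pM$ on the support, and $\mu_Z\ge\operatorname{mult}_ZM$ for every connected centre $Z\subset N$.

For a set $\Sigma$ of members of $E$ and a rational number $w\ge1$, let $Z(\Sigma,w)$ be the union of those components of
$$N\cap\bigcap_{H\in\Sigma}H$$
along which $M$ has multiplicity $w$. This is an admissible centre. As in Step 1, it is independent of the presentation.

Say that $(\Sigma,w)$ *occurs* if $Z(\Sigma,w)\ne\emptyset$. Some pair occurs as long as the support is nonempty. Choose the occurring pair that maximizes $(-|\Sigma|,w)$ lexicographically. Break ties by the lexicographic order on subsets of the ordered list $E$. Blow up $Z(\Sigma,w)$, and repeat.

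To prove termination, let $p$ lie in the chosen centre. By minimality of $|\Sigma|$, the coefficient in $M$ at $p$ of each $H\in\Sigma$ exceeds $w-1$. The coefficient of $F$ in $M'$ is $w-1$. Suppose that $(\Sigma',w')$ occurs at a point $p'$ after the blow-up.

* If $F\notin\Sigma'$, the same pair occurred before. It differs from $(\Sigma,w)$, because the strict transforms of $N$ and of the members of $\Sigma$ have no common point over the centre.
* If $F\in\Sigma'$, choose $H\in\Sigma$ whose strict transform misses $p'$. Replacing $F$ by $H$ gives a pair that occurred before, with the same cardinality and strictly larger weight. So $(-|\Sigma'|,w')<(-|\Sigma|,w)$.

Thus either the maximum of $(-|\Sigma|,w)$ drops, or it stays the same and fewer sets attain it. Since $|\Sigma|\le\dim Y$, and $w\ge1$ lies in $\frac1a\mathbb Z$, the process terminates. This defines $R_r$ and proves (a).

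### Proof of (b), (c) and (d)

We have checked at each step that the construction depends only on the equivalence class. An empty member of $E$ contributes an empty stage to $T_r$ and belongs to no occurring $\Sigma$. This proves (b).

For (c), tightness, equivalence and the formation of $\mathfrak C_H$ are preserved by smooth pull-back. So $T_r$ satisfies (c) by induction. The numbers $\mu_p$ and $\operatorname{mult}_pM$, the centre of Step 1, and the subschemes $Z(\Sigma,w)$ also commute with pull-back.

Consider a round of Step 2. If $\nu$ is attained on the pull-back, the companion pulls back to the companion. If it is not attained, the pulled-back companion has empty support, so every centre of that round pulls back to the empty set. Likewise, in Step 3 the chosen centre pulls back either to the chosen centre or to the empty set. This proves (c).

For (d), the data $\mathfrak D$ and $\mathfrak D^+$ have the same local presentations. The divisor $M$ on $Y^+$ restricts to the divisor $M$ on $Y$. Every number, centre and auxiliary presentation above is computed from these. Passing from $Y$ to $Y^+$ preserves equivalence, so the uses of $R_{r+1}$ and $R_{r+c+1}$ agree by induction. ∎

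## 5. Principalization and resolution

For an ideal $I$ on a smooth $Y$, take $E=\emptyset$. Let $\mathfrak D(I)$ be the datum of codimension $0$ given by the pairs $(g,1)$, where $g$ runs over local generators of $I$. It permits the sequences in which each centre lies in $V(I_i)$, where at a blow-up $I_{i+1}=e^{-1}\sigma^*I_i$. Put $R(I)=R_0(\mathfrak D(I))$.

**Proof of Theorem B(1).** At the end of $R(I)$ we have $I_s=\mathcal O$, so $I\mathcal O_{Y_s}=\mathcal O(-B)$. Functoriality is Theorem 4.1(c). ∎

Components of $Y$ on which $I$ is nilpotent are deleted along the way, as they must be.

**Lemma 5.1.** *Let $Y\subset Y^+$ be a closed embedding of smooth superschemes, of pure codimension $c$. Let $I^+\subset\mathcal O_{Y^+}$ be the preimage of $I$. Then $R(I^+)$ and $R(I)$ have the same centres.*

*Proof.* Write locally $Y=V(z_1,\dots,z_c)$. For $0\le r\le c$, restrict the generators of $I^+$, with weight one, to $V(z_1,\dots,z_r)$. Since $z_1,\dots,z_r\in I^+$, these presentations are equivalent to $\mathfrak D(I^+)$. With the empty presentation off $Y$, they form a datum $\mathfrak D^r$ of codimension $r$.

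If $r<c$, then $\mu=1$ on the support, because $z_{r+1}\in I^+$. So Step 1 does nothing, and the first companion is equivalent to $\mathfrak D^r$. There are no old divisors. Hence $R_r(\mathfrak D^r)=R_{r+1}(\mathfrak D^{r+1})$.

Finally $\mathfrak D^c$ is equivalent to $\mathfrak D(I)^+$, and Theorem 4.1(d) applies. ∎

Taking $I=0$ shows that, for the ideal of a connected smooth subscheme, $R$ is the single blow-up of that subscheme.

### Proof of Theorems A and B(2)

**The embedded construction.** Let $X\subset Y$ be a generically nonsingular closed subscheme of a smooth $Y$. Let $Z_i\subset Y_i$ be the centres of $R(I_X)$.

Let $U$ be a component of $X_{\rm sm}$. Over the open set $Y\setminus(X\setminus U)$, the sequence reduces to the single blow-up of $U$. So there is a unique index $i$ such that the earlier centres miss this open set and $Z_i$ meets it in $U$. Let $X'_U$ be the component of $Z_i$ containing $U$.

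Then $X'_U$ is smooth, is the closure of $U$ in $Y_i$, and maps properly to $X$. It is a centre contained in no exceptional divisor. So the exceptional divisors cut out an snc divisor $D_U$ on it, disjoint from $U$.

We check that $D_U$ contains every point $p'\in X'_U\setminus U$. The image $p$ of $p'$ is a singular point of $X$ in the closure of $U$. Let $j\le i$ be the first index for which $Z_j$ meets the fibre over $p$. On a small neighbourhood of $p$, the centre $Z_j$ is the first centre of the algorithm.

Shrink this neighbourhood so that $X$ lies in a connected smooth subscheme $N$ with the same tangent space at $p$. The ideal of $X$ in $N$ is nonzero, so it has finite order at every point. Its order is at least two at $p$, and is one at smooth points of $X$. By Lemma 5.1 and Step 2, the first centre lies where this order is maximal. It therefore misses $U$ in this neighbourhood.

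Since $p$ is in the closure of $U$, we get $j<i$. So the whole fibre over $p$ in $Y_i$ lies in the exceptional divisors.

Thus $\coprod_U(X'_U,D_U)$ is a resolution of $X$. Call it $\operatorname{Res}(X\subset Y)$. For irreducible $X$ it is an embedded resolution as in Theorem B(2).

This construction commutes with smooth morphisms to $Y$. Indeed, the centres pull back by Theorem 4.1(c), and the smooth locus pulls back to the smooth locus. Since smooth morphisms are open, the components of the pull-back of $X'_U$ correspond bijectively to those of the pull-back of $U$. By Lemma 5.1, the construction is also unchanged when $Y$ is embedded with pure codimension in a larger smooth superscheme.

**Independence of the embedding.** An isomorphism over $X$ between two resolutions is unique if it exists, because $X_{\rm sm}$ is schematically dense in both. So the question is local on $X$.

By the previous paragraph, we may shrink and enlarge two given ambient spaces until they are affine superspaces $\mathbb A_1$ and $\mathbb A_2$. Extend $X\to\mathbb A_2$ to a morphism $\mathbb A_1\to\mathbb A_2$. Its graph embeds $\mathbb A_1$ in $\mathbb A_1\times\mathbb A_2$ and induces the diagonal embedding of $X$. The same holds with the indices exchanged, so
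$$\operatorname{Res}(X\subset\mathbb A_1)=\operatorname{Res}(X\subset\mathbb A_1\times\mathbb A_2)=\operatorname{Res}(X\subset\mathbb A_2).$$

For arbitrary generically nonsingular $X$, the resolutions of its affine open subsets therefore glue, together with their divisors.

**Functoriality.** Let $X_1\to X$ be smooth. Locally, $X\subset Y$, and $X_1$ is cut out in an open subset of $X\times\mathbb A^{a|b}$ by equations with an invertible maximal Jacobian submatrix. Lifting these equations gives a smooth morphism $Y^\sharp\to Y$ with $X_1=X\times_YY^\sharp$ locally. So the resolution of $X_1$ is locally the pull-back of that of $X$. The local isomorphisms are unique and hence glue. ∎

### Proof of Corollary C

(1) Let $\xi$ be a vector field, and let $\eta_1,\eta_2$ be the coordinates of $\mathbb A^{0|2}$. Put $\varepsilon=\eta_1$ if $\xi$ is odd, and $\varepsilon=\eta_1\eta_2$ if $\xi$ is even. Then $1+\varepsilon\xi$ is an automorphism of $X\times\mathbb A^{0|2}$. By Theorem A it lifts to $(X',D)\times\mathbb A^{0|2}$. The lift equals $1+\varepsilon\xi$ on a dense open set. Hence $\xi$ preserves $\mathcal O_{X'}$ and the ideal of $D$.

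(2) The projection and the action $G\times X\to X$ are both smooth. So $G\times(X',D)$ is the resolution of $G\times X$, and it is also the pull-back of $(X',D)$ along the action. This gives a morphism $G\times X'\to X'$ preserving $D$. The axioms of an action hold on a dense open set, hence everywhere.

(3) The quotient $G/K$ exists by [MZ2], and $G$ and $G/K$ are smooth in characteristic zero. We use Chevalley's argument. Choose a finite-dimensional subrepresentation $V\subset k[G]$ containing generators of the ideal $I_K$ of $K$. Then $K$ is the stabilizer of $V\cap I_K$. So $G/K$ is an orbit in a super Grassmannian, and it is locally closed by [BZ].

Its schematic closure $X$ is proper and $G$-stable. By (2), $X'$ is a smooth equivariant compactification of $G/K$. Let $I$ be the ideal of the schematic image of
$$G\times(X'\setminus G/K)_{\rm red}\to X'.$$
It is $G$-stable, and its zero set is the boundary. Apply Theorem B(1) to $I$. The projection and the action are smooth surjections that pull $I$ back to the same ideal. So every centre is $G$-stable, and the exceptional divisors form the required boundary. ∎

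**Example 5.2 (failure in characteristic $p$).** Let $q\ge2$ be prime to $p$. Put $C=\{y^q=x^p\}$ and $X=C\times\mathbb A^{0|1}$, with odd coordinate $\theta$. Then $\partial_\theta$ and $\theta\partial_x$ are odd vector fields on $X$, with bracket $\partial_x$.

They cannot both lift to a resolution $X'$. Otherwise the even field $\partial_x$ would lift. It would preserve the ideal generated by odd functions, and so descend to $X'_{\rm red}$. But $X'_{\rm red}$ is the normalization $x=t^q$, $y=t^p$, on which $\partial_x=q^{-1}t^{1-q}\partial_t$ has a pole.

The proof of Corollary C(1) used only functoriality. Hence Theorem A fails in characteristic $p$.

## 6. Compactification and factorization

Now $k$ is any perfect field. For smooth $X$, let $J_X$ be the ideal generated by odd functions. It defines $X_{\rm red}$, and $\mathcal V_X=J_X/J_X^2$ is a vector bundle on $X_{\rm red}$. If $X$ is affine, infinitesimal lifting gives a *splitting* $\mathcal O_X\cong\bigwedge\mathcal V_X$ that induces the identity on associated graded rings.

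Fix an irreducible smooth superscheme $U$, with $\mathcal V_U$ of rank $n$. A *frame* $(W,\mathcal V)$ consists of an ordinary smooth variety $W$, containing $U_{\rm red}$ as the complement of an snc divisor $D$, and a vector bundle $\mathcal V$ extending $\mathcal V_U$. A *model* with this frame is a smooth $X\supset U$ with $X_{\rm red}=W$ and $\mathcal V_X=\mathcal V$. We regard the structure sheaves of all models over $W$ as subsheaves of the direct image of $\mathcal O_U$.

### Rescaling

Let $X$ be a model. On a small affine open set, choose even lifts $x_H$ of equations of the components $H$ of $D$, and put $x=\prod x_H$. Choose odd lifts $\theta_1,\dots,\theta_n$ of a basis of $\mathcal V$.

Regard $H$ as a purely even smooth subscheme of $X$. Its ideal is $(x_H,\theta_1,\dots,\theta_n)$. Its blow-up has the single chart $\mathcal O_X[\theta_i/x_H]$, and is a model with frame $(W,\mathcal V(H))$.

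Iterating, we obtain by smooth blow-ups a model $X(B)$ with frame $(W,\mathcal V(B))$, for every effective divisor $B$ supported on $D$. In particular,
$$\mathcal O_{X(\ell D)}=\mathcal O_X[\theta_1/x^\ell,\dots,\theta_n/x^\ell].$$
A section $s$ of $J_U^j$ on our affine open set is a combination of products of $j$ of the $\theta_i$, with coefficients in $\mathcal O_X[1/x]$. So there is a constant $c$, independent of $\ell$, with
$$s\in x^{j\ell-c}\,\mathcal O_{X(\ell D)}. \tag{6.1}$$

**Lemma 6.1.** *Let $X$ be a model with frame $(W,\mathcal V)$.*

*(a) Let $U\to T$ be a morphism of superschemes whose restriction to $U_{\rm red}$ extends to $W$. Then it extends to $X(\ell D)$ for all large $\ell$.*

*(b) Let $\tilde X$ be another model with the same frame. Then $\tilde X(\ell D)=X(\ell D)$ for all large $\ell$. Moreover, let $\tilde x_H,\tilde\theta_i$ be lifts to $\tilde X$ of the same equations and the same basis. Then for large $\ell$ and every $b$,*
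$$(x_H,\theta_1/x^\ell,\dots,\theta_b/x^\ell)=(\tilde x_H,\tilde\theta_1/\tilde x^\ell,\dots,\tilde\theta_b/\tilde x^\ell).$$

*Proof.* (a) Cover $W$ by finitely many small affine open sets, each mapping into an affine open subset of $T$. Each of the finitely many generators of the latter pulls back to a section of $\mathcal O_X$ plus a section of $J_U$. By (6.1), it is regular on $X(\ell D)$ for large $\ell$. The local extensions glue because $U$ is schematically dense.

(b) We may work on one small affine open set. As in (a), $\mathcal O_{\tilde X}\subset\mathcal O_{X(\ell D)}$ for large $\ell$.

We have $\tilde x_H/x_H-1\in J_U$. By (6.1), $\tilde x_H/x_H$ is therefore a unit of $\mathcal O_{X(\ell D)}$ for large $\ell$. We also have $\tilde\theta_i-\theta_i\in J_U^2$, so for large $\ell$
$$(\tilde\theta_i-\theta_i)/x^\ell\in x\,\mathcal O_{X(\ell D)}.$$
Thus $\tilde\theta_i/\tilde x^\ell$ is regular on $X(\ell D)$, and it is congruent modulo $x$ to a unit times $\theta_i/x^\ell$. This gives one inclusion of structure sheaves, and symmetry gives the other. It also gives the equality of ideals. ∎

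Call $\mathcal V'\supset\mathcal V$ an *elementary modification along $H$* if $\mathcal V$ locally has a basis $v_1,\dots,v_n$ such that
$$v_1/h,\dots,v_b/h,\ v_{b+1},\dots,v_n$$
is a basis of $\mathcal V'$, where $h$ is an equation of $H$.

**Lemma 6.2.** *Let $(W,\mathcal V)$ be a frame.*

*(a) For all large $\ell$ there is a model with frame $(W,\mathcal V(\ell D))$.*

*(b) Let $\mathcal V'$ be an elementary modification of $\mathcal V$ along $H$. For large $\ell$, some such model has a smooth closed subscheme supported on $H$ whose blow-up is a model with frame $(W,\mathcal V'(\ell D))$.*

*Proof.* (a) Take a finite affine cover $W_\alpha$ of $W$. Each $U\cap W_\alpha$ is affine, so it has a splitting. This makes $X_\alpha=(W_\alpha,\bigwedge\mathcal V)$ a model of $U\cap W_\alpha$. By Lemma 6.1(b), the rescaled models
$$X_\alpha(\ell D)=\bigl(W_\alpha,\textstyle\bigwedge(\mathcal V(\ell D))\bigr)$$
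agree on overlaps for large $\ell$. So they glue.

(b) In $X_\alpha(\ell D)$, take the ideal generated by $\mathcal O(-H)$ and by $\mathcal V'(\ell D-H)\subset\mathcal V(\ell D)$. In an adapted basis it is $(x_H,\theta_1/x^\ell,\dots,\theta_b/x^\ell)$, with lifts given by the splitting. By Lemma 6.1(b), these ideals agree on overlaps for large $\ell$. They define a smooth subscheme. Blowing it up divides the first $b$ odd coordinates by $x_H$. ∎

### Proof of Theorem D

In case (1), let $U=X_{\rm sm}$ and $W_0=X_{\rm red}$. In case (2), let $U=X$, and let $W_0$ be a proper integral variety containing $U_{\rm red}$ as an open subset, which exists by Nagata's theorem [N].

Extend $\mathcal V_U$ to a coherent sheaf on $W_0$. Take the closure of $U_{\rm red}$ in the Grassmannian of rank $n$ quotients of this sheaf. This closure is proper over $W_0$, and $\mathcal V_U$ extends to a vector bundle on it. Applying $(\mathrm R_m)$ gives a frame $(W,\mathcal V)$ such that $W\to W_0$ is proper and an isomorphism over $U_{\rm red}$.

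By Lemma 6.2(a), there is a model over $W$. Rescale it by $\ell D$ with $\ell\ge1$, and call the result $X'$. The exceptional divisors of the last rescalings along the components of $D$ form an snc divisor with support $X'\setminus U$.

In case (2), $X'$ is proper because $W$ is. In case (1), Lemma 6.1(a) extends $U\to X$ to a morphism $X'\to X$ for large $\ell$. Its reduction is $W\to W_0$. So it is proper, and the preimage of $U$ is $U$. ∎

### Proof of Theorem E

We use classical weak factorization in the following form ([AKMW, Theorem 0.3.1] and [W2]). Suppose that smooth proper varieties $W_1,W_2$ share a dense open set whose complements are snc divisors. Then they are joined by a chain of blow-ups and blow-downs with smooth centres outside that open set. Each variety in the chain is smooth and proper, has snc boundary, and maps to $W_1$ or to $W_2$ by a morphism extending the identity.

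Call two smooth compactifications of $U$ *linked* if they are joined by a chain as in Theorem E.

**Lifting ordinary blow-ups.** Let $Z\subset X_{\rm red}\setminus U_{\rm red}$ be a smooth closed subvariety, and blow it up as a purely even subscheme of $X$. The charts show that the result has reduction $\operatorname{Bl}_ZX_{\rm red}$ and odd bundle $\sigma^*\mathcal V_X(F)$. By classical principalization, we may therefore assume that $X_1,X_2$ are models, with frames $(W_1,\mathcal V_1)$ and $(W_2,\mathcal V_2)$.

**The class of a frame.** Let $(W,\mathcal V)$ be a frame with $W$ proper. Consider all models with frames $(W,\mathcal V(B))$, where $B$ is any divisor supported on $D$. Such models exist by Lemma 6.2(a). Any two are linked: rescale them to the same frame and apply Lemma 6.1(b). Denote their linkage class by $[W,\mathcal V]$. We must show that $[W_1,\mathcal V_1]=[W_2,\mathcal V_2]$.

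**Changing the variety.** Let $\tau:W'\to W$ be a morphism of smooth compactifications of $U_{\rm red}$ with snc boundaries. We claim that
$$[W',\tau^*\mathcal V]=[W,\mathcal V]. \tag{6.2}$$
If $\tau$ is a blow-up with smooth centre, this follows by lifting it as above. In general, apply classical weak factorization to $W'$ and $W$. Every variety in the chain maps to $W$, so we can equip it with the pull-back of $\mathcal V$. The case of a single blow-up then gives (6.2).

Resolving the closure of $U_{\rm red}$ in $W_1\times W_2$ and using (6.2), we may assume that $W_1=W_2=W$.

**Changing the bundle.** After twisting $\mathcal V_2$ by a multiple of $D$, we have $\mathcal V_1\subset\mathcal V_2$. The ideals of minors of this inclusion are trivial on $U_{\rm red}$. By classical principalization and (6.2), we may assume that all of them are invertible.

The inclusion can then be diagonalized locally. Indeed, over a local ring some entry of its matrix generates the ideal of all entries. Row and column operations split off this entry. The ideals of minors of the remaining block are again invertible, so we can continue.

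Thus locally
$$\mathcal V_1=\bigoplus\mathcal O\,v_i,\qquad \mathcal V_2=\bigoplus\mathcal O(B_i)\,v_i,$$
with $B_i\ge0$ supported on $D$. For an effective divisor $B$ supported on $D$, define the global sheaf
$$\mathcal F_B=\mathcal V_1(B)\cap\mathcal V_2.$$
Locally it equals $\bigoplus\mathcal O(\min(B,B_i))\,v_i$. So it is a vector bundle, and $\mathcal F_{B+H}$ is an elementary modification of $\mathcal F_B$ along $H$.

By Lemma 6.2(b), $[W,\mathcal F_B]=[W,\mathcal F_{B+H}]$. Since $\mathcal F_0=\mathcal V_1$ and $\mathcal F_B=\mathcal V_2$ for large $B$, we obtain $[W,\mathcal V_1]=[W,\mathcal V_2]$. ∎
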